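\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uz}{\mathbf{z}}
\newcommand{\uv}{\mathbf{v}}
\newcommand{\ua}{\mathbf{a}}
\newcommand{\ub}{\mathbf{b}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\uw}{\mathbf{w}}
\newcommand{\uU}{\mathbf{U}}

\title{On the density of solutions to Diophantine inequalities of odd degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

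\begin{abstract}
Let $f_1,\ldots,f_R$ be arbitrary real forms of odd degrees at most $d$ in $s$ variables. Schmidt proved that, for large $s$, the inequalities $|f_j(\ux)|<\varepsilon$ have a non-zero integer solution. We show that they have $\gg N^{s-D}$ solutions in $[-N,N]^s$, where $D$ depends only on $R$ and $d$. No rank or Diophantine condition is imposed, and the estimate is uniform in the coefficients. When integer points are counted with a Gaussian weight, it is uniform in $s$ as well. For integral forms this gives an analogue over $\Z$ of Warning's second theorem, valid once $N$ exceeds an arbitrarily small power of the height. We also find many solutions whose coordinates are primes times factors of size at most $N^\eta$, and we show that bounded factors do not suffice.
\end{abstract}

\maketitle

\section{Introduction.}

The study of Diophantine inequalities by analytic methods goes back to Davenport and Heilbronn \cite{DH}. For some classes of forms the solutions can now be counted. These include quadratic forms \cite{EMM,BG}, diagonal forms \cite{Fr1}, and real shifts of rational forms of large rank \cite{Chow}. Each of these results relies on the shape of the forms or on a non-degeneracy assumption.

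For forms of odd degree, the existence of solutions requires no such assumption. Birch \cite{Birch} proved that any system of rational forms of odd degrees in enough variables has a non-trivial rational zero; see \cite{LSZ,DW} for recent bounds. Schmidt extended this theorem in two directions. In 1980 \cite{Sch80} he showed that \emph{real} forms of odd degrees in enough variables are simultaneously small at some non-zero integer point. The case of one cubic form is due to Pitman \cite{Pit}, and explicit bounds for cubic systems are due to Freeman \cite{Fr2}. In 1985 \cite{Sch85} he showed that a fixed system $\FF$ of \emph{rational} forms of odd degrees has $\gg_\FF N^{s-D}$ integer zeros of size at most $N$, with $D$ independent of $s$. That proof applies the circle method to an auxiliary rational system of high rank, which is kept fixed as $N\to\infty$.

Our aim is to prove the common generalization of these two theorems: the bound $N^{s-D}$ holds for arbitrary real forms of odd degrees, at every scale $N$, uniformly in the coefficients. To our knowledge this was not known even for a single cubic form. A direct averaging of the 1980 theorem gives $N^{(1-\epsilon)s}$ solutions when $s$ is large in terms of $\epsilon$, and as far as we know bounds of this shape go back to \cite{Sch80}. We show how to carry out the averaging with a loss that does not depend on $s$ at all.

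\section{Main results.}

Throughout, $\FF=(f_1,\ldots,f_R)$ is a system of real forms in $\ux=(x_1,\ldots,x_s)$ of odd degrees $d_j\le d$. We call it an \emph{odd system}. We write $\|f\|$ for the sum of the absolute values of the coefficients of $f$, and $|\ux|$ and $|\ux|_2$ for the maximum and Euclidean norms. For $E>0$, let $\NN_\FF(N,E)$ be the number of $\ux\in\Z^s$ with
\begin{equation}\label{ineq}
|\ux|\le N,\qquad |f_j(\ux)|\le N^{-E}\|f_j\|\quad(1\le j\le R).
\end{equation}

\begin{thm}\label{box}
There is an integer $D=D(R,d,E)$, and for each $s$ a constant $c=c(R,d,E,s)>0$, such that
\[
\NN_\FF(N,E)\ge c\,N^{s-D}
\]
for every odd system $\FF$ in $s$ variables and every $N\ge1$.
\end{thm}

Taking $E=1$ gives the statement in the abstract. Taking integral forms with $\|f_j\|<N^E$ gives $cN^{s-D}$ exact zeros. Thus the lower bound of \cite{Sch85} already holds in boxes whose side is an arbitrarily small power of the height, with a constant independent of the forms.

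The exponent $D$ has to grow with $E$. Indeed, if $E=k$ and $N$ is a large integer, then \eqref{ineq} for the form $\sum_{i\le k}(3N)^{i-1}x_i$ forces $x_1=\dots=x_k=0$. Our value of $D$ is expressed through the number of variables in Schmidt's theorem on inequalities. It is very large, and we do not try to optimize it.

Theorem \ref{box} follows from a stronger result in which nothing depends on $s$. For $\sigma\ge1$ let $\gamma_\sigma$ be the probability distribution on $\Z$ given by
\[
\gamma_\sigma(k)=\Theta(\sigma)^{-1}e^{-\pi k^2/\sigma^2},\qquad \Theta(\sigma)=\sum_{k\in\Z}e^{-\pi k^2/\sigma^2}.
\]
Given $N_1,\ldots,N_s\ge 1$, let $X_1,\ldots,X_s$ be independent with laws $\gamma_{N_1},\ldots,\gamma_{N_s}$, and put
\[
\uU=(X_1/N_1,\ldots,X_s/N_s).
\]

\begin{thm}\label{main}
There are constants $D$ and $N_0$, depending only on $R,d,E$, with the following property. Let $s\ge1$ be arbitrary, let $N=\min_iN_i\ge N_0$, and let $N^{-E}\le\delta\le\frac12$. Then every odd system $\FF$ satisfies
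\[
\PP\big(|f_j(\uU)|\le\delta\|f_j\|\ \text{ for all } j\big)\ge\delta^{D}.
\]
\end{thm}

Here $\delta$ may be smaller than the spacing of the lattice by any fixed power of $N$. The parity assumption is needed, as $x_1^2+\dots+x_s^2$ shows.

Warning's second theorem \cite{War} says that the zeros of $R$ forms of degree at most $d$ make up a proportion at least $q^{-dR}$ of $\mathbb F_q^s$, whatever the forms and whatever $s$. Theorem \ref{main} with $N_i=N$ and $\delta=N^{-E-d-1}$ gives an analogue over the integers.

\begin{cor}
There are $D$ and $N_0$, depending only on $R,d,E$, such that the following holds for all $s$ and all $N\ge N_0$. If $\FF$ is an odd system with integer coefficients and $\|f_j\|\le N^E$ for all $j$, then the set of its integer zeros has $\gamma_N^{\otimes s}$-measure at least $N^{-D}$.
\end{cor}

The uniformity in the coefficients also produces solutions with nearly prime coordinates.

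\begin{thm}\label{primes}
For $\eta>0$ there is $D=D(R,d,E,\eta)$ such that, for every odd system and all large $N$, there are $\gg N^{s-D}/(\log N)^s$ solutions of \eqref{ineq} of the following kind: $x_i=y_ip_i$ with $p_i$ prime, $y_i\in\Z$, $|y_i|\le N^\eta$, and at most $D$ of the $y_i$ are zero. The implied constant and the threshold for $N$ depend only on $R,d,E,\eta,s$.
\end{thm}

For a fixed system of integral equations, Magyar \cite{Mag} proved that the factors $y_i$ may be taken bounded. For inequalities this is false in any number of variables.

\begin{thm}\label{counter}
For every $s$ there is a real cubic form $C$ in $s$ variables with the following property. Let $\ux\in\Z^s$ satisfy $|C(\ux)|<1$, with $|\ux|$ sufficiently large. Then every non-zero coordinate $x_i$ has $\gg\log|\ux|$ prime factors, counted with multiplicity, and $|x_i|/p>|\ux|^{1/(25s)}$ for every prime $p\mid x_i$.
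\end{thm}

The proof of Theorem \ref{main} has three stages: reduction, selection of a vector, and averaging. We first reduce to the case $s\le\delta^{-4}$. We then take a random $s\times n$ integer matrix $A$, where $n$ depends only on $R,d,E$, and find a short $\uy\in\Z^n$ for which $A\uy$ is a solution. Finally we sum over the possible $\uy$, as in the argument of Varnavides \cite{Var}. There are only $\delta^{-O(n)}$ of them.

The difficulty lies in the law of $A\uy$. If $\uy$ has a common factor, or has slightly the wrong length, then something is lost in each of the $s$ coordinates. We therefore use the parity of the degrees to find a whole lattice of suitable $\uy$. Inside it we construct a primitive vector whose weighted length is prescribed to very high precision. For such a vector the law of $A\uy$ is at most $e^3$ times the law of $(X_1,\ldots,X_s)$.

\section{The main ingredients of the proof.}

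The one deep result that we use is Schmidt's existence theorem.

\begin{thm}[Schmidt \cite{Sch80}]\label{schmidt}
Given $R,d$ and $B>0$, there are $\Omega=\Omega(R,d,B)$ and $M_0=M_0(R,d,B)$ with the following property. For $M\ge M_0$ and any $R$ real forms $g_j$ of odd degrees at most $d$ in $\Omega$ variables, there is $\uv\in\Z^\Omega$ with $0<|\uv|\le M$ and $|g_j(\uv)|\le M^{-B}\|g_j\|$ for all $j$.
\end{thm}

Schmidt's statement has an implied constant independent of the forms, which we have absorbed by increasing $B$. Dividing $\uv$ by the greatest common divisor of its coordinates, we may take it to be primitive.

We need a version for several vectors with disjoint supports. It follows by the block argument of Birch \cite{Birch} and Schmidt \cite{Sch80}, and we include the proof in the Appendix.

\begin{prop}\label{blocks}
Given $R,d,m,B$, there are an integer $n$ and a partition $\{1,\ldots,n\}=I_1\cup\dots\cup I_m$ such that the following holds whenever $M$ is large in terms of $R,d,m,B$. For any $R$ real forms $g_j$ of odd degrees $d_j\le d$ in $n$ variables, there are primitive vectors $\uv_k\in\Z^n$, supported on $I_k$ and with $|\uv_k|\le M$, such that
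\[
|g_j(t_1\uv_1+\dots+t_m\uv_m)|\le M^{-B}\,\|g_j\|\,|\mathbf t|^{d_j}\qquad(\mathbf t\in\R^m,\ 1\le j\le R).
\]
\end{prop}

The second ingredient concerns discrete Gaussians. Let $\sigma\ge1$. Poisson summation gives $\Theta(\sigma)=\sigma\sum_he^{-\pi\sigma^2h^2}$, and hence
\begin{equation}\label{theta}
\sigma\le\Theta(\sigma)\le(1+e^{-\sigma})\sigma,\qquad \sum_k|k|^b\gamma_\sigma(k)\ll_b\sigma^b\quad(b\ge0).
\end{equation}
The next lemma is a pointwise form of a convolution theorem of Micciancio and Peikert \cite{MP}.

\begin{lem}\label{gauss}
Let $n\ge2$, let $\uy\in\Z^n$ be primitive, and let $K$ be large in terms of $n$. Let $a_1,\ldots,a_n$ be independent with laws $\gamma_{\sigma_1},\ldots,\gamma_{\sigma_n}$, where $\sigma_l\ge K|\uy|_2$. Put $\tau^2=\sum_l\sigma_l^2y_l^2$. Then for all $k\in\Z$,
\[
\PP(\ua\cdot\uy=k)\le(1+e^{-K})\,\tau^{-1}e^{-\pi k^2/\tau^2}.
\]
\end{lem}

\begin{proof}
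Put $\Pi=\sigma_1\cdots\sigma_n$, $\uu=(\sigma_ly_l)_l$ and $\Gamma=\{(b_l/\sigma_l)_l:\ub\in\Z^n\}$. The lattice $\Gamma$ has covolume $\Pi^{-1}$, and $|\uu|_2=\tau$. Since $\uy$ is primitive, $\uw\mapsto\uw\cdot\uu$ maps $\Gamma$ onto $\Z$. Hence $\Lambda=\Gamma\cap\uu^\perp$ has covolume $\tau/\Pi$ in $\uu^\perp$. The set $\Gamma_k=\{\uw\in\Gamma:\uw\cdot\uu=k\}$ is a translate of $\Lambda$, lying in a hyperplane at distance $|k|/\tau$ from the origin. By \eqref{theta} and Poisson summation in $\uu^\perp$,
\[
\PP(\ua\cdot\uy=k)\le\Pi^{-1}\sum_{\uw\in\Gamma_k}e^{-\pi|\uw|_2^2}
\le\tau^{-1}e^{-\pi k^2/\tau^2}\sum_{\xi\in\Lambda^*}e^{-\pi|\xi|_2^2},
\]
where $\Lambda^*\subset\uu^\perp$ is the dual lattice.

The integer vectors $\ub=y_j\mathbf e_i-y_i\mathbf e_j$ give elements of $\Lambda$ that span $\uu^\perp$ and have length at most $1/K$. A non-zero $\xi\in\Lambda^*$ has a non-zero integer inner product with one of them, so $|\xi|_2\ge K$. By packing, at most $(2h+3)^n$ points of $\Lambda^*$ have length less than $(h+1)K$. The last sum is therefore at most
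\[
1+\sum_{h\ge1}(2h+3)^ne^{-\pi h^2K^2}\le1+e^{-K}.\qedhere
\]
\end{proof}

The last ingredient is Meyer's theorem, together with Cassels's bound for the least zero of a quadratic form.

\begin{thm}[{\cite{Cas}; see also \cite[Chapter 6]{CasBook}}]\label{cassels}
An indefinite integral quadratic form in five variables, with coefficients of absolute value at most $H$, has a zero $\mathbf t\in\Z^5$ with $0<|\mathbf t|\ll H^2$. The implied constant is absolute.
\end{thm}

\section{Reduction to polynomially many variables.}

The core of the paper is the following case of Theorem \ref{main}.

\begin{thm}\label{core}
Let $E$ be a positive integer. There are a positive integer $n$ and a number $\delta_0>0$, depending only on $R,d,E$, such that the following holds. If $0<\delta\le\delta_0$, $s\le\delta^{-4}$ and $N_i\ge\delta^{-1/E}$ for all $i$, then every odd system satisfies
\[
\PP\big(|f_j(\uU)|\le\delta\|f_j\|\ \text{ for all } j\big)\ge\delta^{n}.
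\]
\end{thm}

We prove it in Sections 5 and 6. First we deduce Theorems \ref{main} and \ref{box}. The first deduction uses Maurey's sampling method \cite{Pis}.

\begin{proof}[Proof that Theorem \ref{core} implies Theorem \ref{main}]
We may discard zero forms and assume $\|f_j\|=1$. Take $n$ and $\delta_0$ from Theorem \ref{core} for the exponent $E'=\lceil E\rceil+1$. Let $\delta_1\le\min(\delta_0,\frac12)$ be small in terms of $R,d,E$, and put $\rho=\delta_1\delta$ and $N_0=1/\delta_1$. Then $\rho\ge N^{-E'}$.

We may write $f_j=\EE\mu_j$, where $\mu_j$ is a random signed monomial of degree $d_j$. Each monomial is drawn with probability equal to the absolute value of its coefficient, and carries the sign of that coefficient. Let $f_j'$ be the average of $k=\lceil\rho^{-3}\rceil$ independent copies of $\mu_j$, chosen independently of $\uU$. For fixed $\uu\in\R^s$ and $b=n+1$, the Marcinkiewicz--Zygmund inequality gives
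\[
\EE|f_j'(\uu)-f_j(\uu)|^{2b}\ll_bk^{-b}\,\EE|\mu_j(\uu)|^{2b}.
\]
By H\"older's inequality and \eqref{theta}, every monomial of degree at most $d$ in $\uU$ has $2b$-th moment $O_{b,d}(1)$. Averaging over $\uU$ and applying Markov's inequality, we obtain
\[
\PP\big(|f_j'(\uU)-f_j(\uU)|>\rho\ \text{ for some }j\big)\ll_{R,d,n}(k\rho^2)^{-b}\le\rho^{n+1}.
\]
Since $\delta_1$ is small, we can fix the forms $f_j'$ so that this probability, now over $\uU$ alone, is at most $\frac12\rho^n$.

The $f_j'$ form an odd system with $\|f_j'\|\le1$. Together they involve at most $Rdk\le\rho^{-4}$ variables. Applying Theorem \ref{core} in these variables, we find that $|f_j'(\uU)|\le\rho$ for all $j$ with probability at least $\rho^n$. Hence $|f_j(\uU)|\le2\rho\le\delta$ for all $j$ with probability at least $\frac12(\delta_1\delta)^n$. As $\delta\le\frac12$, this is at least $\delta^D$ for a suitable $D=D(R,d,E)$.
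\end{proof}

\begin{proof}[Proof that Theorem \ref{main} implies Theorem \ref{box}]
Since $\ux=0$ is a solution, we may assume that $N$ is large in terms of $R,d,E,s$. Put $\sigma=N/\log N$ and $\delta=N^{-E-d}\ge\sigma^{-2(E+d)}$. Apply Theorem \ref{main} with all widths equal to $\sigma$ and with exponent $2(E+d)$, and let $D_1$ be the resulting constant. The set of $\ux\in\Z^s$ with
\[
|f_j(\ux)|\le\delta\sigma^{d_j}\|f_j\|\le N^{-E}\|f_j\|\qquad(1\le j\le R)
\]
has $\gamma_\sigma^{\otimes s}$-measure at least $\delta^{D_1}$. The points with $|\ux|>N$ have total measure $O(se^{-(\log N)^2})$, which is less than $\frac12\delta^{D_1}$. Each point has measure at most $\sigma^{-s}$. Therefore
\[
\NN_\FF(N,E)\ge\tfrac12\delta^{D_1}\sigma^s\gg_sN^{s-(E+d)D_1-1}.\qedhere
\]
\end{proof}

\section{Finding primitive vectors of prescribed length.}

The vectors of Proposition \ref{blocks} are orthogonal, but we have no control over the arithmetic of their lengths. We first pass to a sublattice on which the squared length is a multiple of a sum of four squares.

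\begin{lem}\label{four}
Suppose we are given $25$ pairwise orthogonal non-zero integer vectors of squared length at most $H$. Their integer span contains four pairwise orthogonal vectors with a common squared length $W$, where $1\le W\ll H^{25}$ with an absolute implied constant. Consequently it contains a vector of squared length $Wh$ for every integer $h\ge0$.
\end{lem}

\begin{proof}
Take five of the vectors, say $\uv_1,\ldots,\uv_5$, with squared lengths $w_1,\ldots,w_5$. By Theorem \ref{cassels}, the equation
\[
w_1t_1^2+\dots+w_4t_4^2=w_5t_5^2
\]
has an integer solution with $0<|\mathbf t|\ll H^2$, and necessarily $t_5\ne0$. The vectors $\sum_{i\le4}t_i\uv_i$ and $t_5\uv_5$ are then orthogonal, and they have the same non-zero squared length, which is $O(H^5)$.

Doing this for five disjoint quintuples gives five such pairs $(\ub_i,\ub_i')$, and all ten vectors are pairwise orthogonal. Now solve the same equation with $w_i=|\ub_i|_2^2=|\ub_i'|_2^2$. The four vectors
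\[
\sum_{i\le4}t_i\ub_i,\qquad\sum_{i\le4}t_i\ub_i',\qquad t_5\ub_5,\qquad t_5\ub_5'
\]
have the required properties. The last assertion follows from Lagrange's four squares theorem.
\end{proof}

Ordinary squared lengths are integers, and this is too coarse for our purpose. We therefore introduce weights at several scales.

Let $J\ge1$ be an integer, put $m=1+25(J+1)$, and let $I_1,\ldots,I_m$ be a partition of $\{1,\ldots,n\}$. Set $I_1$ aside, and divide the remaining blocks into groups of $25$, numbered $g=0,\ldots,J$. For $K>1$, put $\theta_l=1+K^{-g}$ if $l$ lies in a block of group $g\ge1$, and put $\theta_l=1$ otherwise. Define
\begin{equation}\label{Y}
q(\uy)=\sum_{l=1}^n\theta_ly_l^2,\qquad
\YY=\big\{\uy\in\Z^n\text{ primitive}:\ K^4-K^{2-J}<q(\uy)\le K^4\big\}.
\end{equation}
Every $\uy\in\YY$ satisfies $|\uy|_2\le K^2$.

\begin{lem}\label{length}
Let $K$ be large in terms of $n$ and $J$. For $1\le k\le m$, let $\uv_k$ be a primitive vector supported on $I_k$ with $|\uv_k|\le K^{1/51}$. Then $\Z\uv_1+\dots+\Z\uv_m$ contains an element of $\YY$.
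\end{lem}

\begin{proof}
We have $w:=|\uv_1|_2^2\le K$. Apply Lemma \ref{four} to each group with $H=nK^{2/51}$. This gives positive integers $W_0,\ldots,W_J\le K$.

We choose integers $l_0,\ldots,l_J\ge0$ in turn, each as large as possible subject to the remainders
\[
r_0=K^4-w-W_0l_0,\qquad r_g=r_{g-1}-K^{-g}W_0W_gl_g\quad(1\le g\le J)
\]
being non-negative. Then $r_0<W_0$, and $r_g<K^{-g}W_0W_g$ for $g\ge1$. In particular
\[
0\le r_g<K^{1-g}W_0\qquad(0\le g\le J).
\]
It follows that $W_gl_g\le K^gr_{g-1}/W_0<K^2$ for $g\ge1$. On the other hand $l_0\ge K^3-2\ge JK^2$. Hence the integers
\[
h_0=l_0-\sum_{g=1}^JW_gl_g,\qquad h_g=W_0l_g\quad(1\le g\le J)
\]
are all non-negative.

By Lemma \ref{four}, the integer span of the vectors of group $g$ contains a vector $\uz_g$ with $|\uz_g|_2^2=W_gh_g$. Put $\uy=\uv_1+\uz_0+\dots+\uz_J$. This vector agrees with $\uv_1$ on $I_1$, so it is primitive. Moreover
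\[
q(\uy)=w+W_0h_0+\sum_{g=1}^J(1+K^{-g})W_gh_g
=w+W_0l_0+\sum_{g=1}^JK^{-g}W_0W_gl_g=K^4-r_J.
\]
Since $0\le r_J<K^{2-J}$, we have $\uy\in\YY$.
\end{proof}

\section{Averaging over sublattices: counting the solutions.}

Let $E,\delta,s,N_i$ be as in Theorem \ref{core}. We fix the parameters
\[
J=20E,\qquad m=1+25(J+1),\qquad B=510E.
\]
Let $n$ and $I_1,\ldots,I_m$ be given by Proposition \ref{blocks} for $R,d,m,B$. They depend only on $R,d,E$. Put
\[
K=\delta^{-1/(5E)},\qquad M=K^{1/51}.
\]
Taking $\delta_0$ small makes $K$ and $M$ as large as we wish in terms of $R,d,E$. Our choices give
\begin{equation}\label{par}
s\le K^J,\qquad N_i\ge K^5,\qquad M^{-B}=\delta^2.
\end{equation}
Define $\theta_l$, $q$ and $\YY$ as in \eqref{Y}. Let $A=(a_{il})$ be a random $s\times n$ integer matrix with independent entries, where $a_{il}$ has law $\gamma_{\sigma_{il}}$ and
\[
\sigma_{il}=N_iK^{-2}\theta_l^{1/2}.
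\]

\begin{lem}\label{dom}
For every fixed $\uy\in\YY$ and every set $S\subseteq\Z^s$,
\[
\PP(A\uy\in S)\le e^3\,\PP\big((X_1,\ldots,X_s)\in S\big).
\]
\end{lem}

\begin{proof}
By \eqref{par} we have $\sigma_{il}\ge K^3\ge K|\uy|_2$. So Lemma \ref{gauss} applies to the $i$-th row of $A$, with $\tau_i^2=N_i^2q(\uy)/K^4$. The definition of $\YY$ gives
\[
1\le N_i/\tau_i\le(1-K^{-J-2})^{-1/2}\le1+K^{-J}.
\]
Using $\tau_i\le N_i$, then \eqref{theta} and $e^{-N_i}\le e^{-K}\le K^{-J}$, we find for every $k\in\Z$ that
\[
\PP\big((A\uy)_i=k\big)\le(1+e^{-K})\,\frac{N_i}{\tau_i}\,\frac{\Theta(N_i)}{N_i}\,\gamma_{N_i}(k)\le(1+K^{-J})^3\gamma_{N_i}(k).
\]
The rows of $A$ are independent, and $(1+K^{-J})^{3s}\le e^3$ by \eqref{par}.
\end{proof}

\subsection*{Proof of Theorem \ref{core}}
We may assume $\|f_j\|=1$ for all $j$. Let
\[
S=\big\{\ux\in\Z^s:\ |f_j(x_1/N_1,\ldots,x_s/N_s)|\le\delta\ \text{ for all }j\big\},
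\]
and consider the random odd system in $n$ variables
\[
g_j(\uy)=f_j\big((A\uy)_1/N_1,\ldots,(A\uy)_s/N_s\big).
\]
Put $\ell_i=N_i^{-1}\sum_l|a_{il}|$. Under this substitution a monomial $x_{i_1}\cdots x_{i_b}$ becomes a form of norm at most $\ell_{i_1}\cdots\ell_{i_b}$. By H\"older's inequality and \eqref{theta}, this product has mean $O_{n,b}(K^{-2b})$. Hence $\EE\|g_j\|\ll_{n,d}K^{-2d_j}$. By Markov's inequality there is $C_1=C_1(R,d,E)$ such that, with probability at least $\frac12$,
\begin{equation}\label{good}
\|g_j\|\le C_1K^{-2d_j}\qquad(1\le j\le R).
\end{equation}

Fix a matrix $A$ satisfying \eqref{good}, and apply Proposition \ref{blocks} to the forms $g_j$. By Lemma \ref{length}, some integer combination $\uy=\sum_kt_k\uv_k$ of the resulting vectors lies in $\YY$. The $\uv_k$ have disjoint supports, so $|\mathbf t|\le|\uy|\le K^2$. Therefore
\[
|g_j(\uy)|\le M^{-B}\cdot C_1K^{-2d_j}\cdot K^{2d_j}=C_1\delta^2\le\delta\qquad(1\le j\le R),
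\]
which says that $A\uy\in S$.

Thus with probability at least $\frac12$ there is some $\uy\in\YY$ with $A\uy\in S$. The set $\YY$ does not depend on $A$, and it has at most $(3K^2)^n$ elements. The union bound and Lemma \ref{dom} give
\[
\tfrac12\le\sum_{\uy\in\YY}\PP(A\uy\in S)\le e^3(3K^2)^n\,\PP\big((X_1,\ldots,X_s)\in S\big).
\]
As $K$ is large, the last probability is at least $K^{-3n}\ge\delta^n$. \qed

\section{Almost prime solutions.}

\begin{proof}[Proof of Theorem \ref{primes}]
We may assume $\eta\le\frac13$. Put $Y=N^\eta$ and $P=N/Y$, and let $D$ be the integer given by Theorem \ref{box} for the exponent $(E+d)/\eta$.

For any primes $p_1,\ldots,p_s\in(P/2,P]$, the forms $f_j(p_1y_1,\ldots,p_sy_s)$ in $\uy$ have norms at most $N^d\|f_j\|$. By Theorem \ref{box} there are $\gg Y^{s-D}$ vectors $\uy$ with $|\uy|\le Y$ for which $\ux=(p_iy_i)_i$ satisfies \eqref{ineq}. This bound is uniform in the primes. Only $O_s(Y^{s-D-1})$ vectors $\uy$ have more than $D$ zero coordinates, and we discard these.

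This leaves $\gg(P/\log N)^sY^{s-D}$ pairs $(\mathbf p,\uy)$. If $x_i\ne0$, then $p_i$ is the largest prime factor of $x_i$, because $p_i>Y$. So each $\ux$ arises from at most $P^D$ pairs, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Choose distinct primes $q_1,\ldots,q_s$ in an interval $[T,T^2]$. Their product $Q$ then satisfies $Q\le q_i^{2s}$ for all $i$. Put
\[
\lambda_i=\sum_{j\ge1}(q_iQ^5)^{-4^j},\qquad L(\ux)=\sum_{i=1}^s\lambda_ix_i,\qquad C(\ux)=L(\ux)(x_1^2+\dots+x_s^2).
\]
Suppose that $|C(\ux)|<1$ and that $|\ux|$ is large. Choose $\kappa=4^j$ with
\[
2Q^{3\kappa}\le|\ux|<2Q^{12\kappa}.
\]
Since $|L(\ux)|<|\ux|^{-2}$, we have $|Q^{5\kappa}L(\ux)|<\frac14Q^{-\kappa}$.

In the series for $Q^{5\kappa}\lambda_i$, the terms before the $j$-th are integers, the $j$-th equals $q_i^{-\kappa}$, and the later terms sum to at most $Q^{-15\kappa}$. Hence the distance from $\sum_ix_iq_i^{-\kappa}$ to the nearest integer is at most
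\[
\tfrac14Q^{-\kappa}+s|\ux|Q^{-15\kappa}\le\tfrac14Q^{-\kappa}+2sQ^{-3\kappa}<Q^{-\kappa}.
\]
This sum lies in $Q^{-\kappa}\Z$, so it is an integer. As the $q_i$ are distinct, $q_i^\kappa$ divides $x_i$ for every $i$.

Now $\kappa\gg\log|\ux|$, which proves the first assertion. For large $\kappa$ we also have $|\ux|<2q_i^{24s\kappa}\le q_i^{25s(\kappa-1)}$. So if $x_i\ne0$ and $p\mid x_i$, then $|x_i|/p\ge q_i^{\kappa-1}>|\ux|^{1/(25s)}$.
\end{proof}

\section{Appendix: Small values on vectors with disjoint supports.}

We prove Proposition \ref{blocks}. Define the sizes $n_k=|I_k|$, for $k=m,m-1,\ldots,1$ in this order, by
\[
n_k=\Omega\big(R\,(m+n_{k+1}+\dots+n_m)^d,\ d,\ B+2d\big).
\]
A monomial of odd degree has odd degree in the variables of at least one block. Assign each monomial of $g_j$ to the first such block. This gives a decomposition $g_j=\sum_kg_{j,k}$ with $\sum_k\|g_{j,k}\|=\|g_j\|$, in which every monomial of $g_{j,k}$ has odd degree in the variables of $I_k$.

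We choose $\uv_1,\ldots,\uv_m$ in turn. At step $k$, substitute $t_l\uv_l$ for the variables of $I_l$ in $g_{j,k}$, for all $l<k$. Write the result as
\[
\sum_\mu\mu\cdot h_{j,k,\mu},
\]
where $\mu$ runs over the monomials in $t_1,\ldots,t_{k-1}$ and the variables of the later blocks, and $h_{j,k,\mu}$ involves only the variables of $I_k$. Each non-zero $h_{j,k,\mu}$ is a form of odd degree at most $d$, and
\[
\sum_\mu\|h_{j,k,\mu}\|\le M^d\|g_{j,k}\|.
\]
At most $(m+n_{k+1}+\dots+n_m)^d$ monomials $\mu$ occur. By the choice of $n_k$, Theorem \ref{schmidt} provides a primitive vector $\uv_k$ supported on $I_k$ with $|\uv_k|\le M$ and
\[
|h_{j,k,\mu}(\uv_k)|\le M^{-B-2d}\|h_{j,k,\mu}\|\qquad\text{for all }j,\mu.
\]
Once all the vectors are chosen, each $\mu$ has absolute value at most $M^d|\mathbf t|^{\deg\mu}$ at the point $\sum_lt_l\uv_l$. Since $\deg\mu+\deg h_{j,k,\mu}=d_j$, we obtain
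\[
\Big|g_{j,k}\Big(\sum_lt_l\uv_l\Big)\Big|\le M^d\cdot M^{-B-2d}\cdot M^d\,\|g_{j,k}\|\,|\mathbf t|^{d_j}.
\]
Summing over $k$ completes the proof. \qed

\end{document}
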